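\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Dynamics of supercritical threshold solutions for energy-critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing energy-critical NLS on $\R^d$, $d\ge3$, for data in $\dot H^1$ whose energy is at most that of the ground state $W$ and whose kinetic energy exceeds that of $W$. We prove that the solution blows up in finite time in both directions, unless it is the special solution $W^+$ up to symmetries. We assume neither radial symmetry, nor finite mass or variance, nor any bound on the solution. Together with the known scattering results, this classifies all solutions with $E(u)\le E(W)$. The main tool is a Morawetz estimate whose vector field is built from the mass density of the solution, one scale at a time.
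\end{abstract}
\maketitle

\section{Introduction}

For $d\ge3$ and $2^*=\frac{2d}{d-2}$, we consider the initial value problem
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=-|u|^{\frac4{d-2}}u,\qquad u(0)=u_0\in\dot H^1(\R^d).
\end{equation}
It has a unique strong solution $u\in C(I;\dot H^1)$ on a maximal interval $I$ (see \cite{CW,KM,KV}), and the energy
\[
E(u)=\frac12\int|\nabla u|^2-\frac1{2^*}\int|u|^{2^*}
\]
is conserved. By the \emph{symmetries} we mean translations in space and time, phase rotation, the scaling $u\mapsto r^{-\frac{d-2}2}u(t/r^2,x/r)$, and time reversal $u\mapsto\overline{u(-t)}$. The ground state
\[
W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\frac{d-2}2}
\]
is a stationary solution and optimizes the Sobolev inequality \cite{Au,Ta}. We write $\mathcal W$ for its orbit under the symmetries. Duyckaerts and Merle \cite{DM} ($d\le5$) and Li and Zhang \cite{LZ} ($d\ge6$) constructed two radial solutions $W^\pm$ of energy $E(W)$. Both converge exponentially to $W$ as $t\to+\infty$, and $\|\nabla W^-\|_2<\|\nabla W\|_2<\|\nabla W^+\|_2$.

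When $E(u_0)\le E(W)$, the dynamics depend on the kinetic energy. If $\|\nabla u_0\|_2=\|\nabla W\|_2$, then $u_0\in\mathcal W$. The subcritical case is now understood.

\begin{theorem}[Subcritical case]\label{lower}
If $E(u_0)\le E(W)$ and $\|\nabla u_0\|_2<\|\nabla W\|_2$, then $u$ scatters in both directions or $u=W^-$ up to symmetries.
\end{theorem}

\emph{Remark.} For $E(u_0)<E(W)$, this is due to Kenig and Merle \cite{KM} for radial data, to Killip and Visan \cite{KV} for $d\ge5$, and to Dodson \cite{Do} for $d=4$. Proofs for $d=3$ are given in the recent preprints \cite{SZ2,CH}. For $E(u_0)=E(W)$, the radial case is in \cite{DM,LZ}. Su and Zhao \cite{SZ} removed the radial assumption for $d\ge5$. The dimensions $d=4$ and $d=3$ were treated later in \cite{MMMZ} and \cite{CWa}.\medskip

The supercritical case
\begin{equation}\label{upper}
E(u_0)\le E(W),\qquad\|\nabla u_0\|_2>\|\nabla W\|_2
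\end{equation}
is left open in \cite{SZ}. For radial data in $H^1$, the solution has a bounded lifespan or equals $W^+$ up to symmetries \cite{KM,KV,DM,LZ}. Duyckaerts and Merle conjectured that their classification needs neither finite mass \cite[Remark 1.3]{DM} nor radial symmetry \cite[Remark 1.4]{DM2}. The strongest result we know is due to Ma, Miao, Yang, Zhang and Zheng.

\begin{theorem}[\cite{MMYZZ}]\label{known}
Assume \eqref{upper}.

(a) If $u_0$ is radial, or if $(1+|x|)u_0\in L^2$, then $I$ is bounded or $u=W^+$ up to symmetries.

(b) If $d\ge5$ and $\sup_{t\in I,\,t\ge0}\|\nabla u(t)\|_2<(\frac d{d-2})^{\frac{d-2}4}\|\nabla W\|_2$, then $u=W^+$ up to symmetries.
\end{theorem}

\emph{Remark.} For general data, finite time blow-up was open even when $u_0\in H^1$ and $E(u_0)<0$. Localized virial arguments give only the alternative of blow-up or unbounded growth \cite{HR,DWZ}. For subcritical powers, Yang \cite{Ya} and Liu and Yang \cite{LY} recently proved finite time blow-up for nonradial $H^1$ data when the critical index satisfies $0<s_c\le\frac12$. Their multiplier is adapted to one-dimensional marginals of $|u|^2$, and their key estimate fails for $s_c>\frac12$ \cite[Remark 3.3]{LY}. For \eqref{nls}, $s_c=1$.\medskip

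Our main result removes all the additional hypotheses.

\begin{theorem}\label{main}
Let $d\ge3$ and let $u_0\in\dot H^1(\R^d)$ satisfy \eqref{upper}. Then either $I$ is bounded, or $u=W^+$ up to symmetries, in which case $I$ is a half-line.
\end{theorem}

In particular, every nonzero solution with $E(u)\le0$ blows up in finite time in both directions. Combining Theorems \ref{lower} and \ref{main} gives the full classification.

\begin{corollary}
Let $d\ge3$. Every solution of \eqref{nls} with $E(u)\le E(W)$ scatters in both directions, blows up in finite time in both directions, or is one of $W$, $W^-$, $W^+$ up to symmetries.
\end{corollary}

The plan of the proof is as follows. We differentiate $\int X\cdot\operatorname{Im}(\bar u\nabla u)$ for a bounded vector field $X$. The virial identity corresponds to $\nabla X=\mathrm I$, and one would like this to hold wherever $u$ concentrates. That is impossible: $u$ may concentrate along a long thin filament, and the derivative of a bounded field along a long line has small mean. We show that this is the only loss. We construct $X$ so that $\mathrm I-\sym\nabla X$ is almost nonnegative everywhere and almost of rank one at all points of concentration, on all scales at once. An anisotropic Sobolev inequality shows that losing one direction does not lower the threshold $E(W)$. The resulting monotonicity formula forces a forward global solution to converge exponentially to $W$.

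A multiplier that depends on the solution is the idea of \cite{Ya,LY} and, earlier, of the interaction Morawetz estimate \cite{CKSTT}. Our construction is in the spirit of Uchiyama's scale-by-scale method \cite{Uc}, and the rank-one conclusion resembles the theorems of \cite{Al,DR}. The martingale we use is that of stochastic localization \cite{El}, and one identity in the Appendix is McCann's displacement convexity computation \cite{Mc}. Anisotropic dilations are used for the subcritical case in \cite{CWa}. The passage from a virial inequality to exponential convergence follows the scheme of \cite{DM}.\medskip

\textbf{Organization of this paper:} Section 2 contains variational and Gaussian preliminaries. Section 3 constructs the vector field and proves the virial inequality. Section 4 proves exponential convergence to $W$, and Section 5 proves Theorem \ref{main}. Two error estimates stated in Section 3 are proved in Section 6 (Appendix).

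\section{Preliminaries}

Put
\[
N(u)=\int|u|^{2^*},\qquad N_W=N(W)=\|\nabla W\|_2^2=dE(W),\qquad D(u)=N(u)-N_W .
\]
The sharp Sobolev inequality reads $\|\nabla u\|_2^2\ge N_W(N(u)/N_W)^{\frac{d-2}d}$. Let
\[
\mathcal U=\{u\in\dot H^1:E(u)\le E(W),\ D(u)>0\}.
\]
Data satisfying \eqref{upper} lie in $\mathcal U$. This set is invariant under the flow, because $E(u)\le E(W)$ and $D(u)=0$ imply $u\in\mathcal W$. We write
\[
\rho=|u|^2,\qquad j=\operatorname{Im}(\bar u\nabla u)=\rho v,\qquad\|w\|_\rho^2=\int\rho|w|^2,
\]
so that $\operatorname{Re}(\nabla\bar u\otimes\nabla u)=\nabla|u|\otimes\nabla|u|+\rho\,v\otimes v$.

\begin{lemma}\label{var}
If $u\in\mathcal U$ and $D=D(u)$, then $\|\nabla u\|_2^2\le N(u)$ and
\[
\|v\|_\rho^2+E(W)-E(u)\lesssim\min(D,D^2).
\]
If $D$ is small, then $|u|$ is within $O(D)$ in $\dot H^1$ of a rescaled translate of $W$.
\end{lemma}

\begin{proof}
We have $\|\nabla u\|_2^2=2E(u)+\frac{d-2}dN(u)\le N(u)$. Moreover,
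\[
\|v\|_\rho^2+2(E(W)-E(u))+\Big[\|\nabla|u|\|_2^2-N_W\big(1+\tfrac D{N_W}\big)^{\frac{d-2}d}\Big]
=N_W+\tfrac{d-2}dD-N_W\big(1+\tfrac D{N_W}\big)^{\frac{d-2}d}.
\]
The three terms on the left are nonnegative, and the right side is $O(\min(D,D^2))$. By the Bianchi--Egnell inequality \cite{BE}, the bracket controls the squared distance from $|u|$ to the multiples of rescaled translates of $W$. The multiple is $1+O(D)$, since $N(|u|)=N_W+D$.
\end{proof}

The bound on $v$ is of the type introduced by Banica \cite{Ba}. We also use the standard modulation estimate (\cite{DM}, \cite[Lemmas 4.5 and 4.6]{SZ}, \cite[Section 2]{MMYZZ}): for solutions in $\mathcal U$ with $E(u)=E(W)$,
\begin{equation}\label{mod}
\dist_{\dot H^1}(u(t),\mathcal W)\lesssim D(u(t))\qquad\text{whenever $D(u(t))$ is small.}
\end{equation}

\begin{lemma}\label{aniso}
If $E(\varphi)\le E(W)$ and $D(\varphi)\ge0$, then $d\|\partial_e\varphi\|_2^2\ge N_W-\frac12D(\varphi)$ for every unit vector $e$.
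\end{lemma}

\begin{proof}
Write $\|\partial_e\varphi\|_2^2=aN_W/d$, $\|\nabla\varphi\|_2^2=(a+(d-1)b)N_W/d$ and $D(\varphi)=\nu N_W$. Applying the Sobolev inequality to all volume preserving dilates of $\varphi$ gives $ab^{d-1}\ge(1+\nu)^{d-2}$. The energy bound gives
\[
b\le\beta(a):=\frac{2+(d-2)(1+\nu)-a}{d-1}.
\]
Suppose $a<a_0:=1-\nu/2$. We have $\beta(a_0)=1+\nu-\frac\nu{2(d-1)}\ge a_0$, so $a\beta(a)^{d-1}$ is strictly increasing on $[0,a_0]$. Hence
\[
(1+\nu)^{d-2}<a_0\beta(a_0)^{d-1}\le(1-\tfrac\nu2)(1+\nu)^{d-1}e^{-\frac\nu{2(1+\nu)}}.
\]
This contradicts $e^{\frac\nu{2(1+\nu)}}\ge1+\frac\nu2-\frac{\nu^2}2$.
\end{proof}

Solutions satisfy the local conservation laws $\partial_t\rho=-2\dv j$ and
\[
\partial_tj=-2\dv\operatorname{Re}(\nabla\bar u\otimes\nabla u)+\tfrac12\nabla\Delta\rho+\tfrac2d\nabla|u|^{2^*}.
\]
A dot will denote $\frac12\partial_t$. Let $X$ be a vector field with $X,\nabla X,\nabla^2X,\dot X\in C(I;L^d\cap L^\infty)$. Then
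\begin{equation}\label{mor}
\frac12\frac d{dt}\int X\cdot j=\mathcal F(u):=\mathcal V+\mathcal S(|u|),
\end{equation}
where
\[
\mathcal V=\int\dot X\cdot j+\rho\,v\cdot(\nabla X)v,\qquad
\mathcal S(g)=\int\nabla g\cdot(\nabla X)\nabla g-\tfrac1d(\dv X)g^{2^*}+\tfrac14\nabla\dv X\cdot\nabla(g^2).
\]
Since $W$ is stationary, $\mathcal S(W)=0$ for every such $X$. The first conservation law also gives, for Lipschitz $g\in L^d$,
\begin{equation}\label{flux}
\Big|\frac d{dt}\|gu(t)\|_2\Big|\le2\big\||\nabla g|\,v\big\|_\rho .
\end{equation}

Finally we recall some facts about Gaussian averages. Let $G_s$ be the Gaussian density with covariance $s\mathrm I$, and let $u\ne0$. Put
\[
\rho_s=G_s*\rho,\qquad\bar w=\bar w_s=\frac{G_s*(\rho w)}{\rho_s},\qquad\ell=\nabla\log\rho_s=\overline{\nabla\rho/\rho}.
\]
When $x$ and $s$ are fixed, we write
\[
\av g=\int G_s(x-\xi)g(\xi)\,d\xi,\qquad\zeta=\frac{\xi-x}{\sqrt s}.
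\]
We will use the Gaussian Poincar\'e inequality in the form
\begin{equation}\label{poin}
\av{(1+|\zeta|^2)|g-\av g|^2}\lesssim s\av{|\nabla g|^2}.
\end{equation}
For $w\in L^2(\rho)$ define functions of $x$ by
\[
e_s[w]^2=s\av{|\nabla\bar w_s|^2},\qquad\mathsf S[w]^2=\int_0^\infty e_s[w]^2\,\frac{ds}s,\qquad\mathsf M[w]^2=\sup_s\av{|\bar w_s|^2}.
\]
Let $y$ be distributed according to $\rho\,dy$, let $\beta_s$ be an independent Brownian motion, and set $\xi_s=y+\beta_s$. We write $\E$ for the integral with respect to this measure, and $\E_s$ for conditional expectation given $(\xi_{s'})_{s'\ge s}$. The measure may be infinite. It is $\sigma$-finite on each of these $\sigma$-algebras, so the $L^2$ theory of martingales applies.

\begin{lemma}\label{mart}
For $w\in L^2(\rho)$ we have $\E_s\,w(y)=\bar w_s(\xi_s)$ and, for $s_1<s_2$,
\begin{equation}\label{incr}
\E|\E_{s_1}w-\E_{s_2}w|^2=\int_{s_1}^{s_2}\!\!\int\rho_s|\nabla\bar w_s|^2\,d\xi\,ds.
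\end{equation}
Moreover $\|\mathsf S[w]\|_\rho\le\|w\|_\rho$ and $\|\mathsf M[w]\|_\rho\le2\|w\|_\rho$.
\end{lemma}

\begin{proof}
The first formula is Bayes' rule. For \eqref{incr}, integrate the identity
\[
(\partial_s-\tfrac12\Delta)(\rho_s|\bar w_s|^2)=-\rho_s|\nabla\bar w_s|^2.
\]
Since $\int\rho\av g=\int\rho_sg$, this also bounds $\mathsf S[w]$. Finally $\mathsf M[w](y)^2\le\E[\sup_s|\E_sw|^2\mid y]$, and Doob's inequality applies.
\end{proof}

Throughout, $L=\mathsf M[\nabla\rho/\rho]$. Thus $\av{|\ell|^2}\le L^2$ and $\|L\|_\rho\le4\|\nabla u\|_2$.

\section{The vector field and the virial inequality}

Given parameters $\delta,\epsilon>0$, set
\[
\Theta_s=\epsilon^{-1}s^{\frac d2-1}\rho_s,\qquad\mathcal L_R=\int_0^{R^2}\min(1,\Theta_{4s})\,\frac{ds}{\sqrt s}.
\]
A point $x$ is \emph{dense} if $\sup_ss^{\frac d2-1}\rho_s(x)>\delta$. We call $R>0$ and $J\in\mathbb N$ \emph{admissible} for $u$ if, on all of $\R^d$,
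\[
\Theta_s\le1\ \text{ for }s\ge R^2,\qquad s^{\frac d2-1}\rho_s\le\delta\ \text{ for }s\le R^2e^{-J}.
\]
By H\"older's inequality and density of test functions, $s^{\frac d2-1}\|\rho_s\|_\infty\to0$ as $s\to0$ and as $s\to\infty$. The convergence is uniform for $u$ in a compact subset of $\dot H^1$. In particular, one $J$ serves for a whole compact time interval.

\begin{proposition}\label{field}
For every $\delta\in(0,\frac12)$ there are $\epsilon>0$ and maps $\rho\mapsto X$, indexed by $R$ and $J$, with the following properties. The construction commutes with translation and scaling, and \eqref{mor} holds along every solution. If $R,J$ are admissible for $u\ne0$, there is a field $\Sigma_*$ of symmetric matrices such that:

(a) $|X|\le\delta\mathcal L_R$.

(b) $|\sym\nabla X-(\mathrm I-\Sigma_*)|\le\delta$ and $0\le\Sigma_*\le(1+\delta)\mathrm I$. At every dense point, the second largest eigenvalue of $\Sigma_*$ is at most $\delta$.

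(c) $|\Sigma_*(x)-\Sigma_*(x')|\le\delta\big(1+|x-x'|(L(x)+L(x'))\big)$.

(d) $\|\nabla\dv X\|_\rho\le\delta\|\nabla u\|_2$.

(e) $\mathcal V\le(1+\delta)\|v\|_\rho^2$.
\end{proposition}

Here $\dot X$ is the derivative of $X$ in the direction $\dot\rho=-\dv j$, so $\mathcal V$ and $\mathcal F$ are defined for a single function $u$.

To prove the proposition, we let $\eta>0$ be small depending on $\delta$, and set
\[
K=8\log(2/\delta),\qquad\epsilon=\delta e^{-5K/\eta}.
\]
In Sections 3.1, 3.2 and 6, implicit constants depend only on $d$ and $\delta$. We index the scales by $s=R^2e^{-n}$, so that $\partial_n=-s\partial_s$.

\subsection{A logarithmic potential}
Define the following functions of $\Theta=\Theta_s$:
\[
f=\eta\log(1+\Theta),\qquad\lambda=\frac{\eta\Theta}{1+\Theta},\qquad p=\frac1\Theta\int_0^\Theta\lambda\,d\Theta .
\]
A prime denotes $\Theta\frac d{d\Theta}$. Then
\[
f'=\lambda=p+p',\qquad0\le\lambda'=\lambda-\lambda^2/\eta,\qquad\lambda/2\le p\le\lambda\le\eta,\qquad\nabla f=\lambda\ell .
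\]
Set
\[
P=G_s*f,\qquad Z=-s\nabla P,\qquad B=\nabla Z=-s\nabla^2P.
\]

Comparing Gaussians gives
\begin{equation}\label{harn}
\Theta_s(\xi)\le2e^{|\xi-x|^2/2s}\,\Theta_{2s}(x).
\end{equation}
Taking logarithms and averaging, we obtain
\begin{equation}\label{fP}
f_s(x)\le P_{2s}(x)+C\eta,\qquad f_{2s}(\xi)\le P_{8s}(x)+C\eta(1+|\zeta|^2).
\end{equation}
Let $\mu(\xi)$ be the mean of $|y-\xi|^2/s$ for the probability density $G_s(\xi-y)\rho(y)/\rho_s(\xi)$. Then $s|\ell|^2\le\mu$ and $s|\nabla\ell|\lesssim1+\mu$. Jensen's inequality gives $e^{\mu/4}\le2\Theta_{2s}/\Theta_s$. By concavity of the logarithm, $\frac\Theta{1+\Theta}\log\frac Y\Theta\le\log(1+Y)$ for all $Y>0$. Hence
\begin{equation}\label{df}
\lambda\mu\le8f_{2s},\qquad s|\nabla f|^2\le8\eta f_{2s},\qquad s|\nabla^2f|\lesssim f_{2s}.
\end{equation}

The next lemma drives the construction. It says that the trace of $B$ on \emph{any} two-plane dominates the derivative of $P$ in the scale. We identify a subspace with its orthogonal projection.

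\begin{lemma}\label{trace}
Let $\Pi\subset\R^d$ be a subspace of dimension $k$. Put $b=\zeta+\sqrt s\,\ell$ and
\[
\mathcal R_\Pi=\frac s{2\eta}\av{|\Pi\nabla f|^2}+\frac12\av{p|\Pi^\perp b|^2}.
\]
Then
\begin{gather}
\tr(\Pi B)\ge\partial_nP+(\tfrac k2-1)\av\lambda+\mathcal R_\Pi,\label{star}\\
s|\nabla P|^2\lesssim\eta\mathcal R_\Pi,\qquad s\av{|\Pi^\perp\nabla f|^2}\lesssim\eta(\mathcal R_\Pi+\av\lambda).\label{star2}
\end{gather}
\end{lemma}

\begin{proof}
By scaling and translation, take $s=1$ and $x=0$. The heat equation for $\rho_s$ gives
\[
\partial_nf=(1-\tfrac d2)\lambda-\tfrac12\Delta f-\tfrac12(\lambda-\lambda')|\ell|^2,
\]
and $\partial_nP=\av{\partial_nf}-\frac12\Delta P$. Therefore
\[
\tr(\Pi B)=\partial_nP+(\tfrac k2-1)\av\lambda+\tfrac12\av{(\lambda-\lambda')|\Pi\ell|^2}+\tfrac12\sum_eT_e,
\]
where $e$ runs over an orthonormal basis of $\Pi^\perp$ and
\[
T_e=2\partial_e^2P+\av\lambda+\av{(\lambda-\lambda')\ell_e^2}.
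\]
Note that $(\lambda-\lambda')|\Pi\ell|^2=|\Pi\nabla f|^2/\eta$. Gaussian integration by parts gives
\[
\partial_e^2P=\av{\lambda\zeta_e\ell_e},\qquad\av{\lambda\zeta_e^2}=\av{\lambda+\lambda'\zeta_e\ell_e},\qquad\av{p''\ell_eb_e}=\av{p'(\zeta_eb_e-\partial_eb_e)}.
\]
Since $\lambda'=p'+p''$, we find
\[
T_e=\av{\lambda b_e^2-\lambda'b_e\ell_e}=\av{p\,b_e^2+p'\partial_eb_e}.
\]
Here $p'\ge0$. Also $b(\xi)$ is the conditional mean of $y$ given $\xi$, so $\partial_eb_e$ is a conditional variance and is nonnegative. This proves \eqref{star}.

Next, $\partial_eP=\av{(p+p')\ell_e}=\av{p\,b_e}$. Use this for $e\perp\Pi$, and $\partial_eP=\av{\partial_ef}$ for $e\in\Pi$. Cauchy--Schwarz then gives the first bound in \eqref{star2}. The second follows from $\partial_ef=\lambda(b_e-\zeta_e)$ and
\[
\av{\lambda\zeta_e^2}=\av{\lambda+\lambda'\zeta_e(b_e-\zeta_e)}\le\av\lambda+\tfrac14\av{\lambda b_e^2}.\qedhere
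\]
\end{proof}

\subsection{Construction of the vector field}
For each $x$ we solve an ordinary differential equation in $n\in[0,J]$. The unknowns are a symmetric matrix $\Sigma$ and a number $\gamma>0$. Put
\begin{gather*}
m=\Sigma\big((1+\delta)\mathrm I-\Sigma\big),\qquad M=\gamma^4m,\qquad\phi=(\gamma P/K-1)_+^4,\\
\Gamma=s\av{\nabla f\otimes\nabla f},\qquad Q=s|\nabla P|^2+\tr(m\Gamma m).
\end{gather*}
The equation is
\begin{equation}\label{ode}
\partial_n\Sigma=-\sym(MB),\qquad\partial_n\log\gamma=-\phi-\eta^{-1/2}\gamma Q,\qquad\Sigma|_{n=0}=\mathrm I,\quad\gamma|_{n=0}=1.
\end{equation}
We define
\[
X=\int_0^JMZ\,dn,\qquad\Sigma_*=\Sigma|_{n=J}.
\]
The factor $m$ keeps $\Sigma$ between two barriers. The factor $\gamma^4$ slows the process once it has achieved its purpose. All integrals in $n$ below are over $[0,J]$ unless limits are shown.

Let $\sigma_1\ge\dots\ge\sigma_d$ be the eigenvalues of $\Sigma$, and let $l_i=\log\frac{\sigma_i}{1+\delta-\sigma_i}$. For almost every $n$ there is an orthonormal eigenbasis $(e_i)$ with $\partial_n\sigma_i=e_i\cdot(\partial_n\Sigma)e_i$. Thus
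\begin{equation}\label{eig}
\partial_nl_i=-(1+\delta)\gamma^4\,e_i\cdot Be_i,\qquad l_i|_{n=0}=\log(1/\delta).
\end{equation}
Hence the solution exists on $[0,J]$, and $0<\Sigma<(1+\delta)\mathrm I$. For $s$ in a compact range, $\Theta_s$ and its spatial derivatives belong to $C^1(I;L^d\cap L^\infty)$. Therefore $X$ has the regularity required in \eqref{mor}.

From now on $R$ and $J$ are admissible. Then $P\le\eta$ for $n\le0$. By \eqref{star} with $k=0$, we have $\partial_nP\le\eta$. So $\partial_n(\gamma P)<0$ whenever $\gamma P=2K$. Integrating also the equation for $\gamma$, we get
\begin{equation}\label{clock}
\gamma P\le2K,\qquad\int\gamma\phi\,dn\le1,\qquad\int\gamma^2Q\,dn\le\sqrt\eta.
\end{equation}
Since $\gamma$ decreases in $n$, \eqref{fP} and \eqref{df} give, with $\gamma$ evaluated at $x$,
\begin{equation}\label{df2}
s|\nabla f(\xi)|^2\lesssim\eta\gamma^{-1}(1+|\zeta|^2),\qquad s|\nabla^2f(\xi)|\lesssim\gamma^{-1}(1+|\zeta|^2).
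\end{equation}
Let $a=\min(1,\sqrt s\,L)$. Then $s\av{|\nabla f|^2}\lesssim\eta\gamma^{-1}a^2$. We put the remaining derivatives on the Gaussian and use Cauchy--Schwarz. This gives, for $1\le i\le4$,
\begin{gather}
s^{i/2}|\nabla^iP|\lesssim\sqrt{\eta/\gamma}\;a,\qquad|\Gamma|+s^{i/2}|\nabla^i\Gamma|\lesssim\eta a/\gamma,\label{data}\\
s^{-1/2}|Z|+|mB|+\sqrt s\,|m\nabla B|\lesssim\sqrt Q,\qquad\sqrt s\,|m(\nabla\Gamma)m|\lesssim\sqrt{Q\eta/\gamma}.\label{dataQ}
\end{gather}

\begin{lemma}\label{state}
The pair $\omega=(\Sigma,\log\gamma)$ satisfies
\[
\sqrt s\,|\nabla\omega|\lesssim\sqrt{\eta a},\qquad s|\nabla^2\omega|\lesssim\sqrt\eta\,a,\qquad\int\gamma s|\nabla\omega|^2\,dn\lesssim\sqrt\eta.
\]
\end{lemma}

\begin{proof}
By \eqref{data}, the Jacobian in $\omega$ of the right side of \eqref{ode} is $O(\sqrt\eta)$, apart from a nonpositive diagonal entry coming from $\phi$. So if $\partial$ is a derivative in $x$ or in $t$,
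\begin{equation}\label{gron}
|\partial\omega(n)|\lesssim\int_0^ne^{(n-n')/8}F_\partial(n')\,dn',
\end{equation}
where
\[
F_\partial=\gamma^4|m\,\partial B|+\gamma\sqrt\phi\,|\partial P|+\eta^{-1/2}\gamma\big(s|\nabla P||\partial\nabla P|+|m(\partial\Gamma)m|\big).
\]
For a spatial derivative, \eqref{data} and \eqref{dataQ} give
\begin{equation}\label{src}
\sqrt s\,F_\partial\lesssim\min\big(\sqrt\eta\,a,\ (\gamma Q+\eta\gamma\phi)^{1/2}\big).
\end{equation}
For $n'\le n$ we have $s'=se^{n-n'}$ and $a(n')\le a(n)^{1/2}e^{(n-n')/4}$. The first bound follows. The third follows from Young's convolution inequality, the monotonicity of $\gamma$, and \eqref{clock}.

The second derivatives of the right side of \eqref{ode} in $\omega$ are bounded. So $\nabla^2\omega$ obeys \eqref{gron} with a source of size $O(\sqrt\eta\,a/s+|\nabla\omega|^2)=O(\sqrt\eta\,a/s)$. This gives the second bound.
\end{proof}

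\begin{proof}[Proof of Proposition \ref{field}]
(a) By \eqref{data}, $|MZ|\lesssim\sqrt{\eta s}$. Since $|\nabla f|\le\eta|\nabla\Theta_s|\lesssim\eta\Theta_{2s}/\sqrt s$, we also have $|MZ|\lesssim\eta\sqrt s\,\Theta_{4s}$. Hence $|X|\lesssim\sqrt\eta\,\mathcal L_R$.

(b) Put $A_n=\int_0^nMB\,dn'$, so that $\Sigma=\mathrm I-\sym A_n$. By Lemma \ref{state}, \eqref{clock} and \eqref{dataQ},
\begin{equation}\label{DX}
|\nabla X-A_J|\le\int|\nabla M||Z|\,dn\lesssim\int\gamma^4\sqrt s\,|\nabla\omega|\sqrt Q\,dn\lesssim\sqrt\eta.
\end{equation}
It remains to estimate $\sigma_2$. Integration by parts gives
\[
\int_0^n\gamma^4\partial_nP\ge-\eta+\int_0^nP|\partial_n\gamma^4|.
\]
Apply \eqref{eig} and \eqref{star} to the span of $e_1,e_2,e_3$. We get $3l_3\le C-\frac12\int_0^n\gamma^4\av\lambda$. Since $\sigma_3\le2e^{l_3}$, it follows that
\begin{equation}\label{s3}
\int\gamma^4\sigma_3\av\lambda\,dn\lesssim1.
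\end{equation}
Now let $\Pi$ be the span of $e_1,e_2$. As $|m\Pi^\perp|\lesssim\sigma_3$, \eqref{star2} gives
\[
\mathcal R_\Pi\ge\mathcal R:=\big(cQ/\eta-C\sigma_3\av\lambda\big)_+.
\]
By \eqref{eig} and \eqref{star}, at $n=J$,
\begin{equation}\label{l12}
l_1+l_2\le2\log(1/\delta)+1-\int P|\partial_n\gamma^4|\,dn-\int\gamma^4\mathcal R\,dn.
\end{equation}

Let $x$ be dense. Then $\Theta_s(x)>e^{5K/\eta}$ for some $s$, and admissibility forces $R^2e^{-J}<2s<R^2$. By \eqref{fP}, $P_{2s}(x)\ge4K$. So \eqref{clock} gives $\gamma\le\frac12$ at $n=J$, and hence
\[
4\int\gamma^4\phi\,dn+4\eta^{-1/2}\int\gamma^5Q\,dn\ge\tfrac{15}{16}.
\]
If the first term is at least $\frac12$, then $\int P|\partial_n\gamma^4|\ge K/2$, because $P\ge K$ where $\phi>0$. Otherwise $\int\gamma^4Q\ge\sqrt\eta/10$, and \eqref{s3} gives $\int\gamma^4\mathcal R\ge c\eta^{-1/2}-C\ge K/2$. In both cases, \eqref{l12} and the choice of $K$ yield $\sigma_2\le2e^{l_2}\le\delta$.

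(c) Extend $\Sigma$ to be constant for $n\le0$ and for $n\ge J$, and take $s=|x-x'|^2$. At this scale $|\Sigma(x)-\Sigma(x')|\lesssim\sqrt\eta$ by Lemma \ref{state}. By \eqref{data}, the finer scales change $\Sigma$ by $O(\sqrt{\eta s}\,L)$.

Parts (d) and (e) are proved in the Appendix.
\end{proof}

\subsection{The virial inequality}
From here on, except in Section 6, implicit constants depend only on $d$ unless stated otherwise.

\begin{theorem}\label{virial}
There is $\delta_0=\delta_0(d)>0$ such that, for all $\delta\le\delta_0$, all $u\in\mathcal U$ and all admissible $R,J$,
\[
\mathcal F(u)\le-\frac{D(u)}{4d}.
\]
\end{theorem}

\begin{proof}
Suppose the inequality fails for $u_k\in\mathcal U$ and $\delta_k\to0$. Write $g_k=|u_k|$ and $D_k=D(u_k)$, and let $X_k,\Sigma_k$ be the fields of Proposition \ref{field}. We may assume $D_k\to D_\infty\in[0,\infty]$.

At almost every point that is not dense we have, for all $s$,
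\[
|u|\lesssim\sqrt\delta\,s^{-\frac{d-2}4}+\sqrt s\,H,
\]
where $H$ is the Hardy--Littlewood maximal function of $|\nabla u|$. Optimizing in $s$, as in \cite{He}, gives $|u|^{2^*}\lesssim\delta^{\frac2{d-2}}H^2$. Together with part (b), this shows that $\int(\tr\Sigma_k-1)_+g_k^{2^*}=o(N(u_k))$. Parts (b), (d), (e) and Lemma \ref{var} now give
\begin{equation}\label{gen}
\begin{aligned}
\mathcal F(u_k)&\le2E(u_k)-\int\nabla g_k\cdot\Sigma_k\nabla g_k-\frac1d\int(2-\tr\Sigma_k)g_k^{2^*}+o(N(u_k))\\
&\le\frac{N_W-D_k}d-\int\nabla g_k\cdot\Sigma_k\nabla g_k-\frac1d\int(1-\tr\Sigma_k)_+g_k^{2^*}+o(N(u_k)).
\end{aligned}
\end{equation}
If $D_\infty\ge\frac32N_W$, this gives $\limsup\mathcal F(u_k)/D_k\le-\frac1{3d}$, a contradiction. So $D_\infty<\frac32N_W$, and $(u_k)$ is bounded in $\dot H^1$.

We will use the following observation. Suppose that, after rescaling and translating, $g_k\to\varphi\ne0$ weakly and almost everywhere. Then $\delta_kL_k\to0$ locally in measure on $\{\varphi>0\}$, because $\int g_k^2L_k^2$ is bounded. By (c), a subsequence of $\Sigma_k$ converges to a constant matrix locally in measure on this set. Every fixed point is dense for large $k$. So by (b) the limit is $\sigma\,e\otimes e$, with $0\le\sigma\le1$ and $|e|=1$.

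\emph{Case 1: $D_\infty>0$.} Along a subsequence, the profile decomposition \cite{Ge} gives weak limits $\varphi^i$ of rescaled translates of $g_k$ such that
\[
\sum_iN(\varphi^i)=N_W+D_\infty,\qquad\sum_i\|\nabla\varphi^i\|_2^2\le\liminf\|\nabla g_k\|_2^2.
\]
Each profile satisfies $N(\varphi^i)<\frac52N_W<(\frac d{d-2})^{d/2}N_W$, so it has nonnegative energy by the Sobolev inequality. Hence each has energy at most $E(W)$. Since $\|\nabla g_k\|_2^2\le N(g_k)$, some nonzero profile $\varphi$ satisfies $\|\nabla\varphi\|_2^2\le N(\varphi)$. Thus $0\le D(\varphi)\le D_\infty$. By \eqref{gen}, the observation, lower semicontinuity and Lemma \ref{aniso},
\[
\limsup\mathcal F(u_k)\le\frac{N_W-D_\infty}d-\sigma\|\partial_e\varphi\|_2^2-\frac{1-\sigma}dN(\varphi)\le-\frac{D_\infty}{2d}.
\]
This is a contradiction.

\emph{Case 2: $D_\infty=0$.} By Lemma \ref{var} we may assume $g_k=W+h_k$ with $\|\nabla h_k\|_2\lesssim D_k$. By the same lemma and (e), $\mathcal V\le CD_k^2$. The matrices $\sym\nabla X_k$ are bounded, and they converge locally in measure to $A=\mathrm I-\sigma\,e\otimes e$. Let $\mathcal S_0$ be the functional $\mathcal S$ with $\nabla X$ replaced by $A$. Since $\mathcal S(W)=\mathcal S_0(W)=0$,
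\[
\mathcal S(g_k)-\mathcal S_0(g_k)=(\mathcal S-\mathcal S_0)(g_k)-(\mathcal S-\mathcal S_0)(W).
\]
We claim that this is $o(D_k)$. For the first two terms of $\mathcal S$, this follows from dominated convergence. For the third, write $\nabla(g_k^2-W^2)=2g_k\nabla h_k+2h_k\nabla W$. The first piece contributes $O(\delta_kD_k)$ by (d). For the second, we integrate by parts:
\[
\int h_k\nabla\dv X_k\cdot\nabla W=-\int(\dv X_k-\tr A)(\nabla h_k\cdot\nabla W+h_k\Delta W)=o(D_k).
\]
Finally, Lemma \ref{aniso} gives
\[
\mathcal S_0(g_k)=2E(g_k)-\sigma\|\partial_eg_k\|_2^2-\frac{2-\sigma}dN(g_k)\le-\frac{D_k}{2d}.
\]
Hence $\mathcal F(u_k)\le-\frac{D_k}{2d}+o(D_k)$, again a contradiction.
\end{proof}

\section{Exponential convergence to $W$}

In this section $u$ is a solution with $u_0\in\mathcal U$.

\begin{theorem}\label{conv}
If $u$ is defined on $[0,\infty)$, then $E(u)=E(W)$, and there are $W_\infty\in\mathcal W$ and $c,C>0$ such that
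\[
\|u(t)-W_\infty\|_{\dot H^1}+\|u(t)-W_\infty\|_{\dot H^{-1}}\le Ce^{-ct}\qquad\text{for all }t\ge0.
\]
\end{theorem}

\begin{corollary}\label{noglobal}
The solution $u$ is not defined on all of $\R$.
\end{corollary}

Write $D(t)=D(u(t))$, $\kappa(t)=\|v(t)\|_\rho$ and $Y(t)=\int_0^t\kappa$. By Lemma \ref{var},
\begin{equation}\label{kD}
\kappa^2\lesssim D,\qquad\kappa\lesssim D.
\end{equation}
We fix $\delta\le\delta_0$, small depending only on $d$; this also fixes $\epsilon$. Suppose that $R$ is admissible at all times in $[t_1,t_2]$. Then \eqref{mor}, Theorem \ref{virial} and Proposition \ref{field}(a) give
\begin{equation}\label{key}
\int_{t_1}^{t_2}D\,dt\le2d\,\delta\sum_{i=1,2}\|\mathcal L_R(t_i)u(t_i)\|_2\;\kappa(t_i).
\end{equation}
The next lemma replaces conservation of mass.

\begin{lemma}\label{tail}
For $t\ge0$,
\begin{equation}\label{adm}
\|\Theta_s(t)\|_\infty\le2\|\Theta_s(0)\|_\infty+\frac{CY(t)^2}{\epsilon s^2}.
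\end{equation}
Moreover, as $R\to\infty$, uniformly over all $t\ge0$ with $Y(t)\le R^2$,
\[
\|\mathcal L_R(t)u(t)\|_2\le2Y(t)+o(R^2).
\]
\end{lemma}

\begin{proof}
Apply \eqref{flux} with $g^2=G_s(x-\cdot)$ to get
\[
\sqrt{\rho_s(t)}\le\sqrt{\rho_s(0)}+Cs^{-1/2}\int_0^t\big(G_{2s}*(\rho|v|^2)\big)^{1/2}dt'.
\]
Hence, with $Y=Y(t)$, we have $\Theta_s(t)\le2\Theta_s(0)+\Theta_s^1$, where
\[
\|\Theta^1_s\|_\infty\lesssim\epsilon^{-1}Y^2s^{-2},\qquad\|\Theta_s^1\|_1\lesssim\epsilon^{-1}Y^2s^{\frac d2-2}.
\]
This proves \eqref{adm}. Young's inequality gives
\begin{equation}\label{Ld}
\|\Theta_s\|_d\lesssim\epsilon^{-1}\sqrt s\,\|u\|_{2^*}^2 .
\end{equation}
Using this at time $0$, we find $\|\min(1,\Theta_s(t))\|_d\lesssim_{\epsilon,u_0}\sqrt s\,(1+(Y/s)^{2/d})$.

Let $g(x)=\sup_z(\mathcal L_R(t,z)-|x-z|)$. This function is $1$-Lipschitz, and $\mathcal L_R(t)\le g\le2R$. The scales $s\le|x-z|^2/4$ contribute at most $|x-z|$ to $\mathcal L_R(t,z)$. Applying \eqref{harn} to the other scales, we get
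\[
g\le4\int_0^{R^2}\min(1,\Theta_{8s}(t))\,\frac{ds}{\sqrt s},\qquad\text{so that}\qquad\|g\|_d\lesssim_{\epsilon,u_0}R^2.
\]
For any test function $\psi$, we have $\|gu_0\|_2\le2R\|\psi\|_2+\|g\|_d\|u_0-\psi\|_{2^*}$. Thus $\|gu_0\|_2=o(R^2)$. Finally, \eqref{flux} gives $\|gu(t)\|_2\le\|gu_0\|_2+2Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
\emph{Step 1: $Y$ is bounded.} Suppose not. Choose times $t_i\to\infty$ with $Y(t_i)=2^i$, and put $\alpha_i=(t_{i+1}-t_i)^{-1}$. Take $R^2=\Lambda2^i$, with $\Lambda$ large depending on $\epsilon$. For large $i$, Lemma \ref{tail} shows that on $[0,t_{i+2}]$ the radius $R$ is admissible and $\|\mathcal L_Ru\|_2\le9\cdot2^i$.

Apply \eqref{key} between a minimum point of $\kappa$ in $[t_{i-1},t_i]$ and one in $[t_{i+1},t_{i+2}]$. By Cauchy--Schwarz and \eqref{kD},
\begin{equation}\label{rec}
4^i\alpha_i\le\int_{t_i}^{t_{i+1}}\kappa^2\lesssim\int_{t_i}^{t_{i+1}}D\lesssim\delta\,4^i(\alpha_{i-1}+\alpha_{i+1}).
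\end{equation}
As $\delta$ is small, $\alpha_i\le\frac18\max(\alpha_{i-1},\alpha_{i+1})$ for all large $i$.

If $\alpha_{i+1}\ge\alpha_i$ for one such $i$, then $\alpha_i$ grows geometrically from there on. This contradicts $t_i\to\infty$. Otherwise $\alpha_i=O(8^{-i})$, and \eqref{rec} gives $\int_{t_i}^{t_{i+1}}D=O(2^{-i})$. This contradicts $2^i=\int_{t_i}^{t_{i+1}}\kappa\lesssim\int_{t_i}^{t_{i+1}}D$.

\emph{Step 2: decay of $D$.} By Step 1 and Lemma \ref{tail}, one large $R$ is admissible for all $t\ge0$, and $\|\mathcal L_Ru\|_2$ is bounded. Let $t_2\to\infty$ in \eqref{key} along a sequence on which $\kappa\to0$. We obtain
\[
\mathcal I(t):=\int_t^\infty D\le C\kappa(t)\le C'D(t).
\]
Hence $\mathcal I(t)\le Ce^{-ct}$. There are therefore times $\tau_k\to\infty$ with $D(\tau_k)\to0$, and Lemma \ref{var} gives $E(u)=E(W)$.

\emph{Step 3: the limit.} We have $\|\partial_tu\|_{\dot H^{-1}}=\|\Delta u+|u|^{\frac4{d-2}}u\|_{\dot H^{-1}}\lesssim D$. For small $D$ this follows from \eqref{mod}. Otherwise it follows from the bound $N^{1/2}+N^{\frac{d+2}{2d}}\lesssim D$. So $u(t)$ converges to a distribution $W_\infty$, and
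\[
\|u(t)-W_\infty\|_{\dot H^{-1}}\lesssim\mathcal I(t).
\]
By \eqref{mod}, $u(\tau_k)=W_k+o(1)$ in $\dot H^1$, where $W_k\in\mathcal W$ has some scale $r_k$. Hence $W_\infty\in\mathcal W\cup\{0\}$.

Suppose $W_\infty=0$. Testing $u(\tau_k)$ against a bump function adapted to $W_k$ gives $r_k^2\lesssim\mathcal I(\tau_k)$. Take $R^2=\Lambda\mathcal I(\tau_k)$, and use \eqref{adm} with initial time $\tau_k$. For $\Lambda$ large and then $k$ large, $R$ is admissible on $[\tau_k,\infty)$. By \eqref{Ld}, $\|\mathcal L_Ru\|_2\lesssim_\epsilon R^2$ at each time $\tau_{k'}$. Apply \eqref{key} on $[\tau_k,\tau_{k'}]$ and let $k'\to\infty$. This gives
\[
\mathcal I(\tau_k)\lesssim_{\epsilon,\Lambda}\mathcal I(\tau_k)\,\kappa(\tau_k).
\]
That is impossible for large $k$, since $\mathcal I>0$ and $\kappa(\tau_k)\to0$. So $W_\infty\in\mathcal W$, and after a symmetry we may assume $W_\infty=W$.

\emph{Step 4: convergence in $\dot H^1$.} Let $t$ be large and $D(t)\le D_1$, where $D_1$ is small. By \eqref{mod}, $u(t)$ is within $O(D(t))$ of some $W_t\in\mathcal W$. On $\mathcal W$ the weak and strong topologies agree, and pairings with $d+2$ suitable test functions are local coordinates near $W$. Step 3 therefore gives $\|W_t-W\|_{\dot H^1}\lesssim D(t)+e^{-ct}$. The same bound then holds for $u(t)-W$. Since $\Delta W\in\dot H^1$,
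\[
\tfrac{d-2}dD(t)=2\operatorname{Re}\int(u-W)(-\Delta W)+\|u-W\|_{\dot H^1}^2\le Ce^{-ct}+CD(t)^2.
\]
So $D(t)\le Ce^{-ct}<D_1$. By continuity, starting from a large $\tau_k$, this holds for all later times. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{noglobal}]
If $u$ is global, Step 1 applies in both time directions. Then one $R$ is admissible on $\R$, and $\|\mathcal L_Ru\|_2$ is bounded. Let $t_1\to-\infty$ and $t_2\to\infty$ in \eqref{key}, along sequences on which $\kappa\to0$. We get $\int_\R D=0$, contrary to $D>0$.
\end{proof}

\section{Proof of main result}

We use the following uniqueness theorem. It is \cite[Lemma 6.5, Corollary 6.6]{DM} for $d\le5$ and \cite[Theorem 4.1, Corollary 4.2]{LZ} for $d\ge6$.

\begin{proposition}\label{uniq}
Let $u$ be a radial solution on $[0,\infty)$ with $E(u)=E(W)$ and $\|\nabla u_0\|_2>\|\nabla W\|_2$. If $\|u(t)-W\|_{\dot H^1}\le Ce^{-ct}$ for some $c,C>0$, then $u(t)=W^+(t+T)$ for some $T\in\R$.
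\end{proposition}

To apply it we need radial symmetry, which turns out to be automatic.

\begin{lemma}\label{radial}
A solution satisfying $\|u(t)-W\|_{H^1}\le Ce^{-ct}$ for $t\ge0$ is radial.
\end{lemma}

\begin{proof}
Let $O$ be the reflection in a hyperplane $e^\perp$. We must show that $h=u-u\circ O$, which is odd under $O$, vanishes. Let $U(t)$ be the group generated by the linearization of \eqref{nls} at $W$. For $g=g_1+ig_2$, the linearized equation is
\[
\partial_tg_1=L_-g_2,\quad\partial_tg_2=-L_+g_1,\qquad L_-=-\Delta-W^{\frac4{d-2}},\quad L_+=-\Delta-\tfrac{d+2}{d-2}W^{\frac4{d-2}}.
\]
On odd functions, $L_-$ is coercive in $\dot H^1$, and $L_+$ is coercive modulo its kernel $\R\,\partial_eW$ (see \cite{BE}). For odd data, conservation of $(L_+g_1,g_1)+(L_-g_2,g_2)$ therefore bounds $g_2$ in $\dot H^1$, and it bounds $g_1$ modulo $\partial_eW$. Pairing the first equation with a test function shows that the remaining coefficient grows at most linearly. Also $|\frac d{dt}\|g\|_2^2|\lesssim\|\nabla g\|_2^2$.

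Thus $U(t)$ grows at most polynomially on odd functions in $H^1$. Since $U(t)$ is symplectic, the same holds in $H^{-1}$ by duality. By interpolation it holds in $L^2$.

The function $h$ solves the linearized equation up to an error bounded pointwise by $V|h|$, where $\|V(t)\|_{d/2}\lesssim e^{-c't}$ for some $c'>0$. The endpoint Strichartz estimate \cite{KT} on unit time intervals gives, for large integers $k$,
\[
h(k+1)=U(1)h(k)+z_k,\qquad\|z_k\|_2\lesssim e^{-c'k}\|h(k)\|_2.
\]
Because $h$ decays exponentially, $h(k)=-\sum_{i\ge k}U(k-i-1)z_i$. Hence
\[
\sup_{i\ge k}\|h(i)\|_2\lesssim e^{-c'k}\sup_{i\ge k}\|h(i)\|_2.
\]
So $h(k)=0$ for large $k$, and $u=u\circ O$ by uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $I$ is unbounded. By time reversal we may assume $[0,\infty)\subset I$. By Theorem \ref{conv}, $E(u)=E(W)$, and after a symmetry $u(t)-W$ decays exponentially in $\dot H^1\cap\dot H^{-1}\subset H^1$. Lemma \ref{radial} shows that $u$ is radial. Proposition \ref{uniq} then shows that $u$ is a time translate of $W^+$. By Corollary \ref{noglobal}, $I$ is a half-line.
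\end{proof}

\section{Appendix}

Here we prove parts (d) and (e) of Proposition \ref{field}. We use the notation and conventions of Section 3.2.

\begin{proof}[Proof of (d)]
Let $o=\nabla\rho/\rho$, so that $\|o\|_\rho\le2\|\nabla u\|_2$. By Lemma \ref{mart}, it suffices to prove the pointwise bound
\[
|\nabla^2X|\lesssim\sqrt\eta\,(L+\mathsf S[o]).
\]
We have
\[
|\nabla^2X|\lesssim\int\big(\gamma^4|\nabla B|+|\nabla M||B|+|\nabla^2M||Z|\big)\,dn.
\]
By \eqref{data} and Lemma \ref{state}, the last two terms are $O(\eta a^{3/2}s^{-1/2})$, and their integral is $O(\eta L)$. By \eqref{data}, the scales $s\ge L^{-2}$ contribute $O(\sqrt\eta\,L)$ to the first term.

Let $\mathcal J$ be the interval of those $n\in[0,J]$ for which $s\le L^{-2}$. On $\mathcal J$ we have $a=\sqrt s\,L$. Since $|\nabla^2f|\le\lambda|\nabla\ell|+|\ell||\nabla f|$,
\[
|\nabla B|\lesssim\sqrt s\,\av{|\zeta||\nabla^2f|}\lesssim\big(\eta\av{\lambda|\zeta|^2}\big)^{1/2}e_s[o]+L\,\av{|\zeta|^2s|\nabla f|^2}^{1/2}.
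\]
By Cauchy--Schwarz and \eqref{df2}, the last term is $O(L\sqrt{\eta a/\gamma})$. It therefore contributes $O(\sqrt\eta\,L)$.

For the other term, integration by parts gives $\av{\lambda|\zeta|^2}\lesssim\av\lambda+a$. By \eqref{star} with $k=d$, we have $\frac12\av\lambda\le\tr B-\partial_nP$. Then \eqref{data}, \eqref{clock} and the monotonicity of $\gamma$ give $\int_{\mathcal J}\gamma^4\av\lambda\,dn\lesssim1$. By Cauchy--Schwarz in $n$, this term contributes $O(\sqrt\eta\,\mathsf S[o])$.
\end{proof}

\begin{proof}[Proof of (e)]
The expression $\mathcal V$ is quadratic in $v$, so we may assume $\|v\|_\rho=1$. We will show that $\mathcal V\le1+O(\eta^{1/4})$. For fixed $x$ and $s$, put
\[
\tilde v=\av{\bar v},\qquad g=\bar v-\tilde v,\qquad e_s=e_s[v].
\]
The continuity equation gives
\[
\dot f=-\bar v\cdot\nabla f-\lambda\dv\bar v=-\tilde v\cdot\nabla f+r,\qquad r=-g\cdot\nabla f-\lambda\dv\bar v.
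\]
By \eqref{poin} and \eqref{df2}, $\sqrt s\,\av{r^2}^{1/2}\lesssim\sqrt{\eta/\gamma}\;e_s$.

\emph{Step 1: the time derivative of $M$.} The term $-\tilde v\cdot\nabla f$ acts on $P$, $\Gamma$ and their derivatives at $x$ as the spatial derivative $-\tilde v\cdot\nabla$. The term $r$ contributes $O(\sqrt{\eta/\gamma}\,e_s)$ to $s^{(i+1)/2}\nabla^i\dot P$. After one integration by parts and \eqref{df2}, it contributes $O(\sqrt\eta\,\gamma^{-3/2}e_s)$ to $\sqrt s\,\dot\Gamma$. So by \eqref{src}, the source in \eqref{gron} for the time derivative satisfies
\[
\sqrt s\,F_\partial\lesssim\mathsf M[v]\,(\gamma Q+\eta\gamma\phi)^{1/2}+\gamma^{-1/2}e_s.
\]
As in Lemma \ref{state}, it follows that $\int\gamma s|\dot\omega|^2dn\lesssim\mathsf M[v]^2+\mathsf S[v]^2$. By \eqref{clock} and \eqref{dataQ},
\[
\int|\dot M||Z|\,dn\lesssim\eta^{1/4}(\mathsf M[v]+\mathsf S[v]).
\]
Using Lemma \ref{mart} and \eqref{DX}, we conclude that
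\begin{equation}\label{V1}
\mathcal V=\iint\rho\,v\cdot M(\dot Z+Bv)\,dx\,dn+O(\eta^{1/4}).
\end{equation}

\emph{Step 2: the time derivative of $Z$.} Let $w=w_n=Mv$. Then $\int\rho\,v\cdot M\dot Z=-s\int\rho_s\bar w\cdot\nabla\dot f$. We have $\nabla(\rho_sp)=\rho_s\nabla f$ and $\nabla(\rho_sp')=\rho_s\nabla\lambda$. These give the pointwise identity
\begin{align*}
-\rho_s\bar w\cdot\nabla\dot f={}&\rho_s\bar w\cdot(\nabla^2f)\bar v-\rho_s\big[p\tr(\nabla\bar w\nabla\bar v)+p'\dv\bar w\dv\bar v\big]\\
&+\dv\big(\rho_sp\,(\bar w\cdot\nabla)\bar v+\rho_sp'\,\bar w\dv\bar v\big).
\end{align*}
The field in the last line is integrable. Indeed, $s|\nabla\bar v|^2\le\mu\,\overline{|v|^2}$, and $\lambda\mu$ is bounded by \eqref{df}. So the divergence integrates to zero.

Multiplied by $s$ and integrated, the first term on the right equals
\[
\int\rho\,v\cdot M\big(-B\tilde v+s\av{(\nabla^2f)g}\big).
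\]
Integrating by parts and using \eqref{poin},
\[
\big|m\,s\av{(\nabla^2f)g}\big|=\big|\av{\sqrt s\,m\nabla f\;(\sqrt s\dv g-\zeta\cdot g)}\big|\lesssim\sqrt Q\,e_s.
\]
By \eqref{clock}, this part contributes $O(\eta^{1/4})$. Thus \eqref{V1} becomes
\begin{equation}\label{V2}
\mathcal V=\mathcal V_0+O(\eta\,\mathcal T)+O(\eta^{1/4}),
\end{equation}
where
\[
\mathcal V_0=\iint\rho\,v\cdot MB(v-\tilde v)\,dx\,dn,\qquad\mathcal T^2=\iint s\rho_s|\nabla\overline{w_n}|^2\,d\xi\,dn.
\]

\emph{Step 3: approximating $A_k$ by a predictable sequence.} From now on we index $\xi$ and the conditional expectations by $n$ instead of $s$. For integers $k\le J$, put $A_k^*=A_{k-3}(\xi_k)$, with $A_n=0$ for $n\le0$. We claim that for every $y$,
\begin{equation}\label{osc}
\sum_{k=0}^J\E\big[|A_k(y)-A_k^*|^2\mid y\big]\lesssim\sqrt\eta.
\end{equation}

Fix $z\in\R^d$ and let $\theta=|z-y|/\sqrt s$. Write $\partial_n(A(z)-A(y))$ as
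\[
\gamma(z)^4\big(m(z)-m(y)\big)B(z)+\gamma(z)^4m(y)\big(B(z)-B(y)\big)+\big(\gamma(z)^4-\gamma(y)^4\big)m(y)B(y).
\]
The first term is $O(\sqrt\eta\,|A(z)-A(y)|)$, by \eqref{data}. By Lemma \ref{state}, $|\log\gamma(z)-\log\gamma(y)|\lesssim\sqrt\eta\,\theta$. Cauchy--Schwarz with respect to $G_s(y-\cdot)$ gives
\[
|m(y)(B(z)-B(y))|\lesssim\sqrt{Q(y)}\;\theta e^{\theta^2}.
\]
Gronwall's inequality therefore yields
\[
|A_{k-3}(z)-A_{k-3}(y)|\lesssim\int_0^{k-3}e^{(k-n)/8}\,(\gamma^4\sqrt Q)(y)\,\theta e^{2\theta^2}\,dn.
\]
Now take $z=\xi_k$. Given $y$, the vector $(z-y)/\sqrt s$ is Gaussian with covariance $e^{n-k}\mathrm I$, and $e^{n-k}\le e^{-3}<\frac18$. Hence $\E[\theta^2e^{4\theta^2}\mid y]\lesssim e^{n-k}$. Also $|A_k(y)-A_{k-3}(y)|\lesssim\int_{k-3}^k\gamma^4\sqrt Q\,dn$. By the inequalities of Minkowski and Young, the left side of \eqref{osc} is $O(\int\gamma^8Q\,dn)$. The claim follows from \eqref{clock}.

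\emph{Step 4: $\mathcal T\lesssim1$.} Let $\Delta_k=\E_{k+1}-\E_k$, and let $\|\cdot\|$ be the $L^2$ norm for $\E$. On $[k,k+1]$ write $w_n=w_k+\int_k^n(\partial_nM)v$. By \eqref{incr} and Minkowski's inequality,
\[
\mathcal T^2\lesssim\sum_k\|\Delta_kw_k\|^2+\int\|(\partial_nM)v\|_\rho^2\,dn.
\]
The last term is $O(1)$, because $|\partial_nM|^2\lesssim|\partial_n\gamma|+\gamma^2Q$.

We bound the sum by duality. Let $z_k$ lie in the range of $\Delta_k$, with $\sum\|z_k\|^2=1$. Put $m_k^*=m(\mathrm I-\sym A_k^*)$. Then
\[
\sum_k\E[w_k\cdot z_k]=\E\Big[v\cdot\sum_k\gamma_k^4(y)\,m_k^*z_k\Big]+\E\Big[v\cdot\sum_k\gamma_k^4(y)\big(m_k(y)-m_k^*\big)z_k\Big].
\]
The second term is $O(\eta^{1/4})$, by Cauchy--Schwarz and \eqref{osc}. In the first, $\gamma_k^4(y)$ is decreasing in $k$ and at most $1$. Summation by parts therefore bounds the inner sum by $\max_i|\sum_{k\le i}m_k^*z_k|$. The $m_k^*z_k$ are martingale differences, so Doob's inequality shows that this term is $O(1)$.

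\emph{Step 5: the main term.} Let $V_n=\E_nv$. Since $\tilde v(y)=\E[V_n\mid y]$,
\[
\mathcal V_0=\E\int v\cdot\partial_nA(y)\,(v-V_n)\,dn.
\]
On each interval $[k,k+1]$, replace $V_n$ by $V_{k+1}$. The error is $O(\eta^{1/4})$, because $\int|\partial_nA|^2dn\lesssim\sqrt\eta$ and $\sum_k\|\Delta_kv\|^2\le1$.

Put $d_k=\Delta_kv$ for $k<J$, and $d_J=v-V_J$. Summation by parts and \eqref{osc} give
\[
\mathcal V_0=\sum_{k=1}^J\E[v\cdot A_k(y)d_k]+O(\eta^{1/4})=\sum_{k=1}^J\E[v\cdot A_k^*d_k]+O(\eta^{1/4}).
\]
By orthogonality of martingale differences, $\E[v\cdot A_k^*d_k]=\E[d_k\cdot A_k^*d_k]$. This is at most $\|d_k\|^2$, because $\sym A_n=\mathrm I-\Sigma\le\mathrm I$ everywhere. Since $\sum_k\|d_k\|^2\le1$, we obtain $\mathcal V_0\le1+O(\eta^{1/4})$. Together with \eqref{V2} and Step 4, this proves (e).
\end{proof}

\end{document}
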